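\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ta}{\mathsf{a}}
\newcommand{\tb}{\mathsf{b}}
\newcommand{\tc}{\mathsf{c}}

\begin{document}

\title[Jigsaws over number fields]{Hyperbolic jigsaws and the projective line over a real number field}
\author{Claude}
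\date{Autonomous unpublished manuscript}

\begin{abstract}
A pseudomodular group is a non-arithmetic Fuchsian lattice with cusp set $\QQ\cup\{\infty\}$. Lattices with finitely many orbits on $K\cup\{\infty\}$ are also known for real quadratic fields $K$. We show that they exist for every real number field. More precisely, there are infinitely many commensurability classes of cocompact Fuchsian groups for which $K\cup\{\infty\}$ is exactly the set of endpoints of the lifts of one simple closed geodesic. The groups come from an unbalanced form of the jigsaw construction of Lou, Tan and Vo. In the opposite direction, we show that a lattice with a transcendental trace is determined up to commensurability by any dense set of its fixed points, and in particular by its axes or, if it has any, by its cusps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In \cite{LR}, Long and Reid discovered that the cusp set of a Fuchsian lattice need not determine its commensurability class. Their examples, the {\it pseudomodular} groups, are non-arithmetic and yet have every point of $\QQ\cup\{\infty\}$ as a cusp. Lou, Tan and Vo \cite{LTV1,LTV2} obtained infinitely many commensurability classes of such groups by assembling marked ideal triangles into {\it hyperbolic jigsaws}. In each case the proof is a Euclidean algorithm: the group can always lower the denominator of a rational number.

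The general problem is to describe the action of a lattice $\Gamma<\PGL(2,K)$ on $\PP(K)=K\cup\{\infty\}$, where $K$ is a {\it real number field}, that is, a subfield of $\RR$ of finite degree. For quadratic $K$ there are again lattices with cusp set $\PP(K)$. The first was the Hecke group $G_5$, by work of Leutbecher \cite{Leu}. McMullen \cite{McM1,McM2} proved the same, after conjugation, for all lattice Veech groups with quadratic trace field; see also Panti \cite{Pan}. In degree at least three the picture changes. The corresponding Hecke groups have points over the trace field which are not cusps \cite{AS}, and some such points are fixed by hyperbolic elements \cite{HMTY}. Winsor \cite{Win} recently showed that $G_{18}$ has infinitely many orbits of these. As far as we know, no lattice has been shown to have finitely many orbits on $\PP(K)$ for any field of degree at least three, and no cocompact lattice has been shown to do so for any field at all.

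Our main result gives such lattices for all fields, with a bound on the number of orbits which does not depend on the field.

\begin{thm}{\rm (Theorem \ref{thm:main})}\label{thm:intromain}
Let $K$ be any real number field. There are a cocompact Fuchsian group $\Gamma<\PGL(2,K)$ and a simple closed geodesic $\alpha$ on $\HH/\Gamma$ such that the endpoints of the lifts of $\alpha$ are exactly the points of $\PP(K)$. The group $\Gamma$ has exactly two orbits on $\PP(K)$. There are infinitely many commensurability classes of such groups which are non-arithmetic and have invariant trace field $K$.
\end{thm}

\noindent{\em Remark:}
\begin{itemize}
\item The field need not be totally real. For comparison, $\PSL(2,\OO_K)$ is not discrete when $K\neq\QQ$, and its number of orbits on $\PP(K)$ is the class number.
\item A real number lies in $K$ if and only if a geodesic ray aimed at it spirals onto $\alpha$. Passing to finite index, we get closed surface groups in $\PSL(2,K)$ with finitely many orbits on $\PP(K)$.
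\item We do not obtain a lattice with {\em cusp set} $\PP(K)$ when $d=[K:\QQ]\ge3$, and we do not know if one exists. Winding $n$ times around a cusp improves the height of a point by a factor of about $n$ at the given real place, and can worsen it by about $n^{d-1}$ at the other places. This is why we replace the cusp by a closed geodesic.
\end{itemize}

\medskip

Cocompact lattices in $\PSL(2,\QQ)$ were constructed by Vinberg \cite{Vin}, and Norfleet \cite{Nor} showed that any finite set of rationals consists of hyperbolic fixed points of some non-uniform lattice in $\PSL(2,\QQ)$. Over $\QQ$, a jigsaw with a single tile already gives all the rationals, and they form one orbit.

\begin{thm}{\rm (Theorem \ref{thm:Q})}
The maps
\[x\mapsto \frac1{1-x},\qquad x\mapsto 2x-2,\qquad x\mapsto 2-\frac1{x-2}\]
generate a cocompact Fuchsian group of signature $(0;2,2,2,3)$ which acts transitively on $\QQ\cup\{\infty\}$.
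\end{thm}

We then return to the question of when boundary data determine a lattice. Besides the question for cusps, there is the conjecture that lattices with the same set of axes are commensurable. Long and Reid \cite{LR0} proved it when both lattices are arithmetic, and McShane \cite{McS} proved it for almost every point of Teichm\"uller space. We show that both questions have a positive answer outside a countable set of conjugacy classes. Let $\Fix(\Gamma)$ be the set of fixed points of hyperbolic and parabolic elements of $\Gamma$.

\begin{thm}{\rm (Theorem \ref{thm:rigid})}
Let $\Gamma_1,\Gamma_2<\PSL(2,\RR)$ be lattices such that $\Fix(\Gamma_1)\cap\Fix(\Gamma_2)$ is dense in $\PP(\RR)$. If some element of $\Gamma_1$ has transcendental trace, then $\Gamma_1$ and $\Gamma_2$ are commensurable.
\end{thm}

By Theorem \ref{thm:intromain}, this statement fails over every real number field. The conjecture on axes remains open for lattices with algebraic traces. Together the two theorems characterize number fields geometrically.

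\begin{cor}{\rm (Corollary \ref{cor:fields})}
A subfield $K\subset\RR$ has finite degree over $\QQ$ if and only if, for some lattice $\Gamma$, the set $\PP(K)$ is a finite union of $\Gamma$-orbits in $\Fix(\Gamma)$.
\end{cor}

The proof of Theorem \ref{thm:intromain} has three parts. We first build a cusped jigsaw over $K$ whose Galois conjugates stay bounded along every path of tiles up to a prescribed length. Here we apply the Voronoi, or Epstein--Penner \cite{EP}, construction to cut-and-project sets, and close up the result by an argument of Bowen \cite{Bow}. Next we cut the jigsaw along a sparse set of sides and unbalance it there by Pisot numbers. This opens the cusp into a geodesic boundary, as in Thurston \cite{Thu}. The main point is to choose the unbalancing so that the second endpoint of the boundary geodesic has bounded denominator and bounded conjugates. Reflection in the boundary then changes denominators by at most a bounded factor. The finiteness argument used for this choice is the one familiar from Pisot expansions \cite{Sch}. The last part is a descent on heights, in the spirit of \cite{LR,McM1,Pan}.

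\medskip

Section \ref{s:jigsaws} introduces unbalanced jigsaws and gives the example over $\QQ$. The three parts of the proof occupy sections \ref{s:tiles}, \ref{s:good} and \ref{s:algorithm}. Section \ref{s:rigid} treats lattices with a transcendental trace.

\section{Unbalanced jigsaws and their groups}\label{s:jigsaws}
Until the end of section \ref{s:algorithm}, $K\subset\RR$ is a number field with ring of integers $\OO$, and $\sigma$ runs over the embeddings $K\to\CC$ other than the inclusion. A {\it Pisot number} is an element $\theta>1$ of $\OO$ with $|\sigma\theta|<1$ for all $\sigma$. Pisot numbers exist by Minkowski's theorem; for $K=\QQ$ they are the integers greater than $1$. The vector $(a,b)\in K^2$ lies over the point $a/b\in\PP(K)$, and $[\xi,\eta]$ is the determinant of two vectors. We identify $\PGL(2,\RR)$ with the full isometry group of $\HH$.

\subsection{Basic definitions}
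We describe tiles by Penner's $\lambda$-lengths \cite{Pen} in place of the marked points of \cite{LTV1}.

\begin{defn}(Tiles, labels and charts)
\begin{enumerate}
\item A {\it tile} is an ideal triangle with a vector of $K^2$, defined up to sign, over each vertex. The side $e$ joining $\xi$ and $\eta$ has {\it label} $\lambda(e)=|[\xi,\eta]|\in K$.
\item A {\it corner} $c$ is a tile with a chosen vertex. Its {\it chart} $z_c$ is the unique element of $\PSL(2,K)$ which takes the chosen vector to $\pm(1,0)$ and the tile to a triangle $(\infty,0,\delta_c)$ with $\delta_c>0$. We call $\delta_c$ the {\it width} of $c$. The sides sent to $[\infty,0]$ and $[\infty,\delta_c]$ are its {\it left} and {\it right} sides.
\end{enumerate}
\end{defn}

Suppose that the left, right and opposite sides of $c$ have labels $\lambda_1,\lambda_2,\lambda_3$. In the chart, the three vectors are $(1,0)$, $(0,\lambda_1)$ and $\lambda_2(\delta_c,1)$, so $\delta_c=\lambda_3/(\lambda_1\lambda_2)$. Thus the cyclically ordered labels determine a tile up to $\SL(2,K)$. The right side $e$ of $c$ is the left side of another corner $\bar c$ of the same tile, and
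\begin{equation}\label{eqn:flip}
z_{\bar c}=\frac{-1}{\lambda(e)^2\,(z_c-\delta_c)}.
\end{equation}

\begin{defn}(Jigsaws, folds and vertex cycles)
\begin{enumerate}
\item A {\it jigsaw} $J$ consists of finitely many tiles, an involution $e\mapsto e'$ of their sides which connects all the tiles, and a positive {\it multiplier} $u(e)\in K$ for each side, such that
\begin{equation}\label{eqn:match}
u(e)/\lambda(e)^2=u(e')/\lambda(e')^2 .
\end{equation}
\item A side with $e'=e$ is a {\it fold}. Its multiplier is not constrained by (\ref{eqn:match}). A side is {\it plain} if $e'\ne e$ and $u(e)=u(e')=1$.
\item If $e$ is the right side of the corner $c$, we put $u_c=u(e)$, and $c^+$ denotes the corner with left side $e'$. The cycles of the permutation $c\mapsto c^+$ are the {\it vertex cycles} of $J$.
\end{enumerate}
\end{defn}

Place one tile of $J$ in $\HH$, and keep attaching copies of tiles, which carry their charts with them, by the rule
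\begin{equation}\label{eqn:glue}
z_{c^+}=u_c\,(z_c-\delta_c).
\end{equation}
By (\ref{eqn:flip}) and (\ref{eqn:match}), the rules at the two ends of a side agree. We obtain a triangulation $\TTT_J$ of a convex subset of $\HH$, with vertices in $\PP(K)$, whose dual graph is the trivalent tree. Let $\Gamma_J<\PGL(2,K)$ be the group of its symmetries which take each corner to a copy of the same corner of $J$.

The two tiles along a fold differ by a $\pi$-rotation, and changing the multiplier slides the center of this rotation along the side. If all multipliers are $1$, then $J$ is balanced in the sense of \cite{LTV1} and the vertices are cusps.

A {\it path} is a sequence of distinct tiles of $\TTT_J$, each adjacent to the next. If it crosses only plain sides, its tiles can be positioned so that adjacent ones have the same vectors at their common vertices. These {\it vertex vectors} of the path are determined by the labels, up to signs and the action of $\SL(2,K)$.

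\subsection{Basic properties}
\begin{defn}
A {\it guide} for $J$ assigns a positive number $y_c\in K$ to each corner, so that $y_{c^+}=u_c\,(y_c-\delta_c)$.
\end{defn}

Suppose that $J$ has a guide, and let $v$ be a vertex of $\TTT_J$. Number the corners at $v$ as $c_i$, $i\in\ZZ$, with $c_{i+1}=c_i^+$, and write $z_i,\delta_i,u_i,y_i$ for their data. Define $\mu_0=1$ and $\mu_{i+1}=u_i\mu_i$. Then (\ref{eqn:glue}) gives
\begin{equation}\label{eqn:fan}
z_i-y_i=\mu_i\,(z_0-y_0).
\end{equation}
Hence the point $v^*=z_i^{-1}(y_i)\in\PP(K)$ does not depend on $i$. We call the geodesic $[v,v^*]$ the {\it wall} at $v$.

\begin{lem}\label{lem:fan}
The product $\mu$ of the multipliers around a vertex cycle is greater than $1$. For every $x$ with $-\infty<z_0(x)<y_0$, there is $j\in\ZZ$ with $0\le z_j(x)\le\delta_j$.
\end{lem}

\begin{proof}
By (\ref{eqn:fan}), the left side of $c_i$ ends at the point $z_0=y_0-y_i/\mu_i$. These numbers increase strictly with $i$. Over one period $y_i$ is unchanged and $\mu_i$ is multiplied by $\mu$. So $\mu>1$, and the numbers increase from $-\infty$ to $y_0$.
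\end{proof}

Let $\widehat\Gamma_J<\PGL(2,K)$ be generated by $\Gamma_J$ and the reflections in the walls, and let $\widehat\Gamma_J^+$ be its orientation preserving subgroup. The translates of the walls under $\widehat\Gamma_J$ will be called {\it mirrors}.

\begin{prop}\label{prop:closed}
Suppose that $J$ has a guide and only one vertex cycle. Then $\widehat\Gamma_J^+$ is a cocompact Fuchsian group, and the mirrors are the lifts of one simple closed geodesic of length $\log\mu$. Their endpoints lie in $\PP(K)$ and form exactly two orbits.
\end{prop}

\begin{proof}
Glued together, the tiles of $J$ form a hyperbolic surface with a cone point of order two on each fold. (If there are folds, two copies of $J$ with each fold joined to its twin form a smooth double cover.) The holonomy around the vertex is hyperbolic, with the wall as its axis. The completion of such a surface is compact. It is obtained by adding a boundary geodesic of length $\log\mu$, onto which the tiles spiral \cite[\S3.4]{Thu}. So the closure $P$ of the union of the tiles of $\TTT_J$ is a convex set bounded by the walls, and $\Gamma_J$ acts cocompactly on $P$ and transitively on the walls.

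The distance between distinct walls is bounded below. By Poincar\'e's theorem, $P$ is a fundamental domain for the group $W$ generated by the reflections in them. Hence $\widehat\Gamma_J=W\rtimes\Gamma_J$ is discrete and cocompact, and the mirrors are disjoint and form one orbit. Since the reflection in a mirror fixes it pointwise, $\widehat\Gamma_J^+$ has the same orbits on mirrors and on their endpoints as $\widehat\Gamma_J$.

An element which preserves $[v,v^*]$ also preserves $P$, after composition with the reflection if necessary. It then lies in $\Gamma_J$. It preserves the orientation of $\HH$ and each side of the wall, so it fixes $v$ and $v^*$. Thus $v$ and $v^*$ lie in different orbits.
\end{proof}

\subsection{An example}
\begin{thm}\label{thm:Q}
Let $f(x)=1/(1-x)$, $g(x)=2x-2$ and $\rho(x)=2-1/(x-2)$. Then $\langle f,g,\rho\rangle$ is a cocompact Fuchsian group of signature $(0;2,2,2,3)$ which is transitive on $\PP(\QQ)$.
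\end{thm}

\begin{proof}
Let $J$ be the tile $(\infty,0,1)$ with all labels $1$, and make each side a fold with multiplier $2$. Then $y=2$ is a guide, and the wall at $\infty$ is $[\infty,2]$. The maps $f$ and $g$ preserve $\TTT_J$ and generate a group which is simply transitive on its corners. The quotient of $P$ by this group is a disk with cone points of orders $2$ and $3$, whose boundary has holonomy $g$. The $\pi$-rotation $\rho$ about $2+i$ inverts $g$. Gluing the boundary circle to itself by $\rho$ gives a closed hyperbolic orbifold with two more cone points of order $2$, and with holonomy group $\langle f,g,\rho\rangle$.

For $x=a/b$ in lowest terms let $h(x)=\max(|a|,|b|,|a-b|)$. This function is $f$-invariant, and equals $1$ only on the $f$-orbit $\{0,1,\infty\}$. We show that any other value can be lowered. Using $f$, assume that $a>b>0$, so $h(x)=a$. If $x=2$, then $\rho(x)=\infty$. Otherwise put $z=x-2$, so that $g$ acts by $z\mapsto 2z$ and $\rho$ by $z\mapsto-1/z$. The numerator and denominator of $z$ are less than $a$ in absolute value, and using $\rho$ we may assume that $z<0$. Choose $j\in\ZZ$ with $z'=2^jz\in[-2,-1]$. If $j\ge0$, the denominator has not grown. If $j<0$, the numerator has not grown, and it bounds the denominator of $z'$. So $x'=2+z'\in[0,1]$ has denominator less than $a$, and this denominator is $h(x')$.
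\end{proof}

\section{Jigsaw sets over a number field}\label{s:tiles}
Any two vertex vectors of the Farey triangulation have integral determinant. The next result is the substitute for this over $K$. It is essential that $C_0$ and $F$ do not depend on $p$.

\begin{prop}\label{prop:plain}
There are a constant $C_0$ and a finite set $F\subset\OO$ of positive numbers, depending only on $K$, with the following property. For each $p\ge1$ there is a jigsaw with only plain sides and with labels in $F$, such that any two vertex vectors $\xi,\eta$ of any path of at most $p$ tiles satisfy
\begin{equation}\label{eqn:tame}
[\xi,\eta]\in\OO\qquad\text{and}\qquad|\sigma[\xi,\eta]|\le C_0\quad\text{for all }\sigma .
\end{equation}
\end{prop}

For $K=\QQ$, two tiles with all labels $1$ suffice. In the rest of this section we assume that $K\ne\QQ$.

\subsection{Tiles from empty ellipses}
Write $K\otimes\RR=\RR\times K'$, and let $\xi'\in K'^2$ be the image of $\xi\in K^2$. Then $\OO^2$ is a lattice in $\RR^2\times K'^2$. Fix a Euclidean norm on $K'^2$. For $g$ in the connected Lie group $G=\SL(2,K')/\{\pm I\}$, let
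\[V_g=\{\xi\in\OO^2\setminus\{0\}:\|g^{-1}\xi'\|\le1\}\subset\RR^2 .\]
All ellipses below are centered at the origin. An ellipse is {\it empty} if it has no point of $V_g$ in its interior. There are constants $C_0,a_0$, independent of $g$, such that:
\begin{itemize}
\item[(a)] every bounded subset of $\RR^2$ contains finitely many points of $V_g$;
\item[(b)] all $\xi,\eta\in V_g$ satisfy (\ref{eqn:tame}), since $g$ preserves determinants;
\item[(c)] every empty ellipse has area at most $a_0$, by Minkowski's theorem, since $g$ preserves volume.
\end{itemize}
If independent vectors $\xi,\eta\in V_g$ lie on an empty ellipse, then $|[\xi,\eta]|$ therefore belongs to the finite set
\[F=\{\lambda\in\OO:\ 0<\lambda\le a_0/\pi,\ |\sigma\lambda|\le C_0\text{ for all }\sigma\}.\]
Such pairs exist: take the circle through a shortest vector, and stretch it in the perpendicular direction until it meets an independent one.

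If an empty ellipse passes through at least three pairs $\pm\xi$ of $V_g$, we call the ideal polygon with all these vertex vectors a {\it cell}. Let $\xi,\eta\in V_g$ be independent vectors on an empty ellipse. In the coordinates $a\xi+b\eta$, the ellipses through them are
\[a^2+2\tau ab+b^2=1,\qquad -1<\tau<1,\]
and their area tends to infinity as $\tau\to\pm1$. For the ellipse to be empty, each point of $V_g$ with $ab>0$ imposes a lower bound on $\tau$, and each point with $ab<0$ imposes an upper bound. By (a) and (c), the empty ellipses form an interval $[\tau_-,\tau_+]\subset(-1,1)$. Such an ellipse passes through a point with $ab>0$ exactly when $\tau=\tau_-$, and through a point with $ab<0$ exactly when $\tau=\tau_+$. If $\tau_-=\tau_+$, the pair $\xi,\eta$ is thus a diagonal of one cell. Otherwise it is a side of exactly two cells, which lie on opposite sides of it.

For independent $\xi,\eta\in\OO^2$, the equation $\|g^{-1}\xi'\|^2=\|g^{-1}\eta'\|^2$ defines a proper analytic subset of $G$. We discard these countably many null sets. Now triangulate each cell by the diagonals from its vertex with the least value of $\|g^{-1}\xi'\|$. This gives a non-empty family $\TTT_g$ of tiles with labels in $F$. Each side of a tile is shared, with the same vectors, by exactly one other tile, which lies on the opposite side. Moreover $\TTT_{\gamma g}=\gamma\TTT_g$ for $\gamma\in\PSL(2,\OO)$.

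\subsection{An invariant measure}
Consider the triples $(g,T,e)$, where $T\in\TTT_g$ and $e$ is a side of $T$. Give this set the product of Haar measure and counting measure, and let $X$ be its quotient by $\PSL(2,\OO)$, which acts freely on the pairs $(T,e)$.

\begin{lem}
The measure of $X$ is positive and finite.
\end{lem}

\begin{proof}
It is positive because $\TTT_g$ is non-empty for almost every $g$. A pair $(T,e)$ is determined by its labels and by an integral matrix $(\xi\ \eta)$ of determinant $\lambda\in F$, whose columns are the ends of $e$. The rows of this matrix span one of the finitely many modules between $\lambda\OO^2$ and $\OO^2$. Two matrices with the same determinant and the same row module differ by $\SL(2,\OO)$. So there are finitely many orbits of pairs $(T,e)$. If a given $T$ belongs to $\TTT_g$, then $g^{-1}$ maps a fixed basis of $K'^2$ into the unit ball, and this confines $g$ to a compact set.
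\end{proof}

Let $S:X\to X$ replace $T$ by the other tile along $e$, and let $R:X\to X$ replace $e$ by the next side of $T$ in counterclockwise order. Then $S^2=R^3=\mathrm{id}$. Both maps preserve the measure, as they only permute the pairs $(T,e)$ over each $g$.

\subsection{Proof of Proposition \ref{prop:plain}}
We follow Bowen's construction of periodic points from an invariant measure \cite[\S2]{Bow}. The {\it type} of $x\in X$ is the function $w\mapsto\lambda(wx)$ on the words $w$ in $S,R$ of length at most $3p$. There are finitely many types. Let $m(\ta,\tb)$ be the measure of the set where $x,Sx$ have types $\ta,\tb$. Let $m(\ta,\tb,\tc)$ be the measure of the set where $x,Rx,R^2x$ have types $\ta,\tb,\tc$. Then
\[m(\ta,\tb)=m(\tb,\ta),\quad m(\ta,\tb,\tc)=m(\tb,\tc,\ta),\quad \sum_{\tb}m(\ta,\tb)=\sum_{\tb,\tc}m(\ta,\tb,\tc).\]
These are homogeneous linear equations with integer coefficients. They therefore have a solution $n$ in non-negative integers with the same support as $m$.

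For each ordered triple take $2n(\ta,\tb,\tc)$ tiles, and assign the types $\ta,\tb,\tc$ to the sides of each in counterclockwise order. A side of type $\ta$ gets the label $\ta(\emptyset)$. There are $6\sum_{\tb}n(\ta,\tb)$ sides of type $\ta$. Divide them into groups of sizes $6n(\ta,\tb)$, and pair the sides of the group $(\ta,\tb)$ with those of the group $(\tb,\ta)$. When $\ta=\tb$ the group has even size, so no folds are needed. Paired sides have equal labels, and we set all multipliers equal to $1$. Let $J$ be a connected component of the result.

The maps $S,R$ also act on the sides of $J$. We claim that $\lambda(we)=\ta(w)$ if $e$ has type $\ta$ and $w$ has length at most $3p$. Write $w=w_1Z$ with $Z\in\{S,R\}$, and let $\tb$ be the type of $Ze$. Since $n$ and $m$ have the same support, some $x\in X$ has type $\ta$ while $Zx$ has type $\tb$. By induction on the length,
\[\lambda(we)=\tb(w_1)=\lambda(w_1Zx)=\ta(w).\]
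Hence every path of at most $p$ tiles in $\TTT_J$ has the same labels as a path in some $\TTT_g$. Now (\ref{eqn:tame}) follows from (b). \qed

\section{Seams and good jigsaws}\label{s:good}
Fix a Pisot number $\theta\ge2$. Choose $l\ge1$ so that $\theta^l\lambda^2$ is Pisot and at least $2$ for every $\lambda\in F$, and put
\[U=\{1,\theta\}\cup\{\theta^l\lambda^2:\lambda\in F\}.\]
From now on, {\em the constants implied by $\ll$, $\gg$ and $\asymp$ depend only on $K$ and $\theta$}. In particular they do not depend on the parameters $N$ and $p$ below.

Fix a positive integer $A$ with $A/(\lambda_1\lambda_2)\in\OO$ for all $\lambda_1,\lambda_2\in F$. We say that $a\in K$ is {\it tame} if $Aa\in\OO$ and $|\sigma a|\ll1$ for all $\sigma$. A non-zero algebraic integer has norm at least $1$ in absolute value, so
\begin{equation}\label{eqn:gap}
|a-b|\gg1\qquad\text{for distinct tame numbers } a,b.
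\end{equation}

\subsection{Seams}
\begin{defn}
Let $p>N\ge1$. A jigsaw with labels in $F$ is {\it $(N,p)$-seamed} if it has a set of sides, called {\it seams} and invariant under $e\mapsto e'$, such that:
\begin{itemize}
\item[(S1)] all other sides are plain, and (\ref{eqn:tame}) holds on each path of at most $p$ tiles which crosses no seam;
\item[(S2)] on every path, more than $N$ tiles lie between successive seam crossings;
\item[(S3)] around every vertex, seams occur after every $p$ corners and nowhere else.
\end{itemize}
It is {\it good} if, in addition, it has one vertex cycle, its multipliers lie in $U$, and it has a guide whose values are tame and satisfy $y_c\asymp p$.
\end{defn}

Conditions (S1)--(S3) do not depend on how the seams are paired with each other, or on their multipliers. By (S2), no tile has two seams.

\begin{lem}\label{lem:seams}
For each $N$ there are $p>N$ and an $(N,p)$-seamed jigsaw in which every seam is a fold.
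\end{lem}

\begin{proof}
We first choose seams in the Farey triangulation. Its edges are the bases $\xi,\eta$ of $\ZZ^2$, up to order and signs. The other edges which can be reached from $\{\xi,\eta\}$ across at most $N$ triangles have the form $\{a\xi+c\eta,\,b\xi+d\eta\}$, where $a,b,c,d$ are bounded in terms of $N$, and $ab$, $cd$ are not both zero. By Dirichlet's theorem and quadratic reciprocity, there is an odd prime $p>N$ modulo which all the non-zero $a,b,c,d$ that occur are non-zero squares. Let $\epsilon$ be a non-square modulo $p$, and let
\[B(\xi,\eta)=\xi_1\eta_1-\epsilon\,\xi_2\eta_2\in\ZZ/p\ZZ .\]
Then $B(\xi,\xi)\ne0$ for every primitive vector $\xi$. Declare $\{\xi,\eta\}$ to be a seam if $B(\xi,\eta)=0$.

The successive edges at $\xi$ are $\{\xi,\eta+k\xi\}$, $k\in\ZZ$, so exactly every $p$th one is a seam. If $\{\xi,\eta\}$ is a seam, its Gram determinant gives $B(\xi,\xi)B(\eta,\eta)=-\epsilon$. If one of the nearby edges above were also a seam, then
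\[ab\,B(\xi,\xi)+cd\,B(\eta,\eta)=0 .\]
This forces both $ab$ and $cd$ to be non-zero, and gives $\epsilon\,ab=cd\,B(\eta,\eta)^2$. So $\epsilon$ would be a square, a contradiction.

Now take the jigsaw $J$ of Proposition \ref{prop:plain} for this $p$. Identify $\TTT_J$ combinatorially with the Farey triangulation, preserving orientation. Then $\Gamma_J$ becomes a finite index subgroup of $\PSL(2,\ZZ)$. Its intersection with the principal congruence subgroup of level $p$ preserves the seams, so they descend to a finite cover of $J$. In this cover, replace the two sides of each seam by two folds, and take a connected component.
\end{proof}

\subsection{Covers and splices}
The {\it graph} of a jigsaw has a vertex for each tile and an edge for each pair $\{e,e'\}$ with $e\ne e'$. A finite connected cover of this graph defines a new jigsaw, in which folds lift to folds. We call it a {\it cover} of $J$. It is $(N,p)$-seamed if $J$ is.

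\begin{lem}\label{lem:cover}
Let $J$ be $(N,p)$-seamed and let $k\ge1$. There is a cover of $J$ in which every vertex cycle covers its image with degree divisible by $k$.
\end{lem}

\begin{proof}
A vertex cycle traces a closed path in the graph, pausing at each fold. No tile has two folds, so this path is non-empty and always leaves a tile through a side different from the one by which it entered. It therefore represents a non-trivial element $\omega$ of the fundamental group of the graph, which is free. Free groups are residually finite $\ell$-groups for each prime $\ell$. For each $\ell\mid k$, choose a finite $\ell$-group quotient in which $\omega^k\neq1$. The order of $\omega$ there is divisible by the $\ell$-part of $k$. Take the cover given by the intersection of the kernels, over all $\ell$ and all vertex cycles.
\end{proof}

To {\it splice} two folds is to pair them with each other instead, with multipliers satisfying (\ref{eqn:match}). They remain seams. This composes the permutation $c\mapsto c^+$ with a transposition. So if the two folds lie on different vertex cycles, these cycles merge into one.

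\subsection{Construction of good jigsaws}
\begin{prop}\label{prop:good}
For each $N$ there is a good $(N,p)$-seamed jigsaw for some $p>N$.
\end{prop}

\begin{proof}
Consider a run of $p$ corners between successive seams at a vertex of a seamed jigsaw, with widths $\delta_1,\dots,\delta_p$. Let $\lambda_0,\dots,\lambda_p$ be the labels of the sides at this vertex, and let $\eta_0,\dots,\eta_p$ be the vectors at their other ends. In the first chart $\eta_j=\lambda_j(\delta_1+\dots+\delta_j,\,1)$. By (S1), the partial sums
\begin{equation}\label{eqn:partial}
\delta_1+\dots+\delta_j=\frac{|[\eta_0,\eta_j]|}{\lambda_0\lambda_j}
\end{equation}
are tame. The widths belong to a fixed finite set. So there is an integer $C_1$, depending only on $K$, such that the total width of a run lies between $p/C_1$ and $D:=C_1p$. Put
\[U_0=\max U,\qquad M=\lceil 2\theta U_0C_1^2\rceil .\]

\medskip
\noindent{\em Step 1: one vertex cycle.} By Lemmas \ref{lem:seams} and \ref{lem:cover}, there is a seamed jigsaw in which all seams are folds and each vertex cycle crosses at least $2M+2$ of them. Number the cycles. On the $i$th cycle choose folds $a_i,b_i$ with at least $M$ folds between them in each direction. For each pair of consecutive cycles splice $b_i$ with $a_{i+1}$, and give each spliced side $e$ the multiplier $\theta^l\lambda(e)^2$. This satisfies (\ref{eqn:match}). The resulting jigsaw $J_1$ has one vertex cycle, which crosses at least $M$ folds between successive spliced sides.

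\medskip
\noindent{\em Step 2: choosing the multipliers.} Travel around this cycle indefinitely. Let $d_k$ be the total width of the run which follows the $k$th seam crossed. Define
\[w_0=D,\qquad w_{k+1}=u_kw_k-d_k .\]
Here $u_k$ is the prescribed multiplier if the $k$th seam is spliced. If it is a fold, we set
\[u_k=\begin{cases}\theta&\text{if } w_k\le2D,\\ 1&\text{if } w_k>2D.\end{cases}\]
At each step $u_k\ge2$ or $w_k>2D$. Hence $w_k\ge D$ for all $k$, by induction. At a fold we have
\[w_{k+1}\le\max(2\theta D,\ w_k-p/C_1).\]
If $w_k\le2\theta D$ before a spliced side, then $w_{k+1}\le2\theta U_0D$, and after the next $M$ folds the value is again at most $2\theta D$. Therefore
\begin{equation}\label{eqn:realbound}
D\le w_k\le2\theta U_0D\qquad\text{for all }k.
\end{equation}

By (\ref{eqn:realbound}), no $M$ consecutive multipliers are all equal to $1$. Choose $\kappa<1$ with $|\sigma u|\le\kappa$ for all $u\in U\setminus\{1\}$ and all $\sigma$. Since the $d_k$ are tame, $|\sigma d_k|\le C_2$ for a constant $C_2$ depending only on $K$. Then $|\sigma w_{k+M}|\le\kappa|\sigma w_k|+MC_2$, and so
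\begin{equation}\label{eqn:conjbound}
\limsup_{k\to\infty}|\sigma w_k|\le\frac{MC_2}{1-\kappa}.
\end{equation}
Also $Aw_k\in\OO$. Thus the $w_k$ take finitely many values. Since $w_{k+1}$ is determined by $w_k$ and the position on the cycle, the sequence is eventually periodic. Say that it repeats after $k_0$ full turns. We keep only the periodic part, which consists of tame numbers by (\ref{eqn:conjbound}).

To the $j$th corner of the run after the $k$th seam assign the value
\[y=u_kw_k-(\delta_1+\dots+\delta_{j-1}).\]
These values satisfy the recursion for a guide. They are tame by (\ref{eqn:partial}). They lie between $w_{k+1}$ and $w_{k+1}+d_k$, so $y\asymp p$.

\medskip
\noindent{\em Step 3: closing up.} Apply Lemma \ref{lem:cover} to $J_1$ with $k=k_0$, and put a copy of the periodic solution on every vertex cycle of the cover. Each fold is crossed once, by one cycle, so it receives a well defined multiplier. We now have a jigsaw with a guide of the required kind, but perhaps with several vertex cycles.

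Fix two different folds in one period of the solution, and let $a_i,b_i$ now be corresponding folds on the $i$th cycle. For each pair of consecutive cycles, splice $a_i$ with $a_{i+1}$ if $i$ is odd, and $b_i$ with $b_{i+1}$ if $i$ is even, keeping the multipliers. Two folds spliced in this way have the same label, the same multiplier and the same values of $y$ at the adjacent corners. So (\ref{eqn:match}) holds and $y$ is still a guide. There is now one vertex cycle.
\end{proof}

\section{A pseudo-Euclidean algorithm}\label{s:algorithm}
We can now prove the main result.

\begin{thm}\label{thm:main}
Let $K$ be a real number field. There are a cocompact Fuchsian group $\Gamma<\PGL(2,K)$ and a simple closed geodesic on $\HH/\Gamma$ whose lifts have endpoint set $\PP(K)$, such that $\Gamma$ has exactly two orbits on $\PP(K)$. Up to conjugacy, there are infinitely many commensurability classes of such groups which are non-arithmetic and have invariant trace field $K$.
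\end{thm}

Throughout this section $J$ is a good $(N,p)$-seamed jigsaw from Proposition \ref{prop:good}. The number $N$ will be chosen last.

\subsection{Heights and denominators}
Let $\Sigma$ be the set of all places of $K$ except the given real one. Normalize the absolute values so that the product formula reads $\prod_{v\in\Sigma}|a|_v=1/|a|$. Put
\[\nu(a,b)=\prod_{v\in\Sigma}\max(|a|_v,|b|_v),\qquad Q(z)=\nu(z,1),\qquad H(z)=\max(1,|z|)\,Q(z).\]
Then $H\ge1$ is the Weil height, with $H(\infty)=1$. For $K=\QQ$, the number $Q(z)$ is the denominator of $z$. By the product formula,
\[Q(a/b)=|b|\,\nu(a,b),\qquad H(a/b)=\max(|a|,|b|)\,\nu(a,b).\]
The following facts are checked one place at a time.
\begin{itemize}
\item[(H1)] If a matrix $g$ has tame entries, then $\nu(g\xi)\ll\nu(\xi)$. In particular $Q(z+y)\asymp Q(z)$ for tame $y$.
\item[(H2)] A fixed element of $\PGL(2,K)$ changes $H$ by a bounded factor. If it fixes $\infty$, it also changes $Q$ by a bounded factor.
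\item[(H3)] If $\mu$ is a product of elements of $U$, then $|\mu|_v\le1$ for all $v\in\Sigma$. Hence $Q(\mu z)\le Q(z)$ and $Q(z/\mu)\le\mu\,Q(z)$.
\end{itemize}

For a tile $T$ of $\TTT_J$ and $x\in\PP(K)$, let $h_T(x)$ be the largest of the three numbers $H(z_c(x))$, where $c$ is a corner of $T$. The maps in (\ref{eqn:flip}) and (\ref{eqn:glue}) belong to a finite set depending only on $K$ and $\theta$. So these three numbers are comparable, and $h_T\asymp h_{T'}$ for adjacent tiles $T,T'$.

\subsection{The descent}
In this subsection $x\in\PP(K)$ is not an endpoint of a wall. In particular it is not a vertex of $\TTT_J$. From any tile $T_0$ there is then an infinite path $T_0,T_1,\dots$ {\it towards $x$}, which leaves each tile through the side facing $x$.

\begin{lem}\label{lem:straight}
Suppose that the part $T_0,\dots,T_n$ of this path crosses no seam, where $1\le n<p$. Then $h_{T_i}(x)\ll h_{T_0}(x)$ for all $i\le n$, and some corner $c$ of one of these tiles satisfies
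\[Q(z_c(x))\ll n^{-1/2}\,h_{T_0}(x).\]
\end{lem}

\begin{proof}
Position the tiles so that they share their vertex vectors, and move $x$ with them. Let $\xi_i,\eta_i$ be the ends of the side between $T_{i-1}$ and $T_i$, and let $\zeta\in K^2$ lie over $x$. Choose the signs so that $\zeta=a_i\xi_i+b_i\eta_i$ with $a_i,b_i>0$. If $c$ is the corner of $T_i$ at $\xi_i$, then $z_c(x)$ is $\pm a_i/(b_i[\xi_i,\eta_i])$ plus $0$ or $\delta_c$. Hence
\begin{equation}\label{eqn:compare}
h_{T_i}(x)\asymp(a_i+b_i)\,\nu(a_i,b_i),\qquad Q(z_c(x))\asymp b_i\,\nu(a_i,b_i).
\end{equation}
The same holds at $\eta_i$ with $a_i$ and $b_i$ exchanged. Also $h_{T_0}(x)\asymp h_{T_1}(x)$.

By (S1) and Cramer's rule, every vertex vector has tame coordinates in each of the bases $\xi_i,\eta_i$. So (H1) gives
\[\nu(a_i,b_i)\ll\nu(a_1,b_1).\]
The positive cones spanned by $\xi_i,\eta_i$ are nested. Thus all these vectors have non-negative tame coordinates in the basis $\xi_1,\eta_1$. If $\phi$ denotes the sum of these two coordinates, then
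\begin{equation}\label{eqn:phi}
a_i\,\phi(\xi_i)+b_i\,\phi(\eta_i)=a_1+b_1 .
\end{equation}
By (\ref{eqn:gap}) we have $\phi(\xi_i),\phi(\eta_i)\gg1$. So $a_i+b_i\ll a_1+b_1$, and the first claim follows from (\ref{eqn:compare}).

There are $n+1$ distinct vectors among the $\xi_i,\eta_i$. By (\ref{eqn:gap}), for $r\ge1$ the number of them with $\phi\le r$ is $\ll r^2$. So one of them, say $\eta_i$, has $\phi(\eta_i)\gg n^{1/2}$. Then $b_i\ll n^{-1/2}(a_1+b_1)$ by (\ref{eqn:phi}), and (\ref{eqn:compare}) gives the second claim.
\end{proof}

In the classical algorithm, one next translates by an integer, which leaves the denominator unchanged. The following lemma replaces this step.

\begin{lem}\label{lem:wall}
For every corner $c$ of $\TTT_J$ there are $x'\in\widehat\Gamma_J\,x$ and a tile $T'$ with
\[h_{T'}(x')\ll Q(z_c(x))+\frac{H(z_c(x))}{p}.\]
\end{lem}

\begin{proof}
Use the notation of (\ref{eqn:fan}) with $c_0=c$, and put $t_i=z_i(x)-y_i=\mu_it_0$. As $x$ is not an endpoint of the wall, $t_0\ne0,\infty$. Let $x'=x$ if $t_0<0$, and let $x'$ be the reflection of $x$ in the wall otherwise. In both cases $z_i(x')=y_i-|t_i|$.

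By Lemma \ref{lem:fan} there is $j$ with $0\le z_j(x')\le\delta_j$. Let $T'$ be the tile of $c_j$. Then
\[|t_j|\ge y_j-\delta_j=y_{j+1}/u_j\gg p,\qquad\text{so}\qquad \frac1{\mu_j}=\frac{|t_0|}{|t_j|}\ll1+\frac{|z_0(x)|}{p}.\]
One of $\mu_j$ and $1/\mu_j$ is a product of multipliers, and $y_0,y_j$ are tame. Hence (H1) and (H3) give
\[h_{T'}(x')\ll Q(z_j(x'))\ll Q(t_j)\le\max\Big(1,\frac1{\mu_j}\Big)Q(t_0)\ll\Big(1+\frac{|z_0(x)|}{p}\Big)Q(z_0(x)).\qedhere\]
\end{proof}

\begin{prop}\label{prop:descent}
Suppose that $N$ is large enough in terms of $K$ and $\theta$. For every tile $T_0$ and every $x\in\PP(K)$ which is not an endpoint of a wall, there are $x'\in\widehat\Gamma_J\,x$ and a tile $T'$ with $h_{T'}(x')\le\frac12h_{T_0}(x)$.
\end{prop}

\begin{proof}
Follow the path towards $x$. If $T_0,\dots,T_N$ crosses no seam, put $k=0$. Otherwise let $T_k$ be the first tile after the first seam. In both cases $T_k,\dots,T_{k+N}$ crosses no seam, by (S2). Also $h_{T_k}(x)\ll h_{T_0}(x)$, by Lemma \ref{lem:straight} and the comparison of adjacent tiles. Applying Lemma \ref{lem:straight} from $T_k$, we find a corner $c$ with
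\[H(z_c(x))\ll h_{T_0}(x),\qquad Q(z_c(x))\ll N^{-1/2}h_{T_0}(x).\]
Lemma \ref{lem:wall} now gives $h_{T'}(x')\le C\,(N^{-1/2}+p^{-1})\,h_{T_0}(x)$, where $C$ depends only on $K$ and $\theta$. Since $p>N$, the factor is at most $\frac12$ for large $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Choose $N$ as in Proposition \ref{prop:descent}, and let $\Gamma=\widehat\Gamma_J^+$. Start with any $x\in\PP(K)$ and any tile $T$. Heights are at least $1$, so after at most $\log_2h_T(x)$ applications of the proposition we reach an endpoint of a wall. Hence $x$ is an endpoint of a mirror. Together with Proposition \ref{prop:closed}, this proves the first assertion.

Fix a Pisot number $\theta_0$. For each rational prime $q$, take $\theta=q\theta_0^n$ with $n$ so large that $\theta$ is Pisot. Let $\Gamma_q$ be the resulting group, and let $\mu_q>1$ be the product of the multipliers around its vertex cycle. Then $\mu_q$ is a Pisot number divisible by $q$. Every other prime factor of its norm divides the norm of $\theta_0\prod_{\lambda\in F}\lambda$, and so belongs to a finite set $E$ independent of $q$.

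The invariant trace field of $\Gamma_q$ is contained in $K$, and contains $\mu_q+\mu_q^{-1}$. If some $\sigma$ fixed this number, then $\sigma\mu_q=\mu_q^{\pm1}$. This is impossible, because $|\sigma\mu_q|<1$ and $\mu_q$ is not a unit. So the invariant trace field is $K$. Since $\mu_q+\mu_q^{-1}$ is not an algebraic integer, $\Gamma_q$ is not arithmetic.

Finally, suppose that a conjugate of $\Gamma_q$ is commensurable with $\Gamma_{q'}$. Then $\Gamma_{q'}$ contains a hyperbolic element whose eigenvalues have ratio $\mu_q^a$ for some $a\ge1$. Represent it by a matrix $\gamma$ over $K$. The eigenvalue $\tr\gamma/(1+\mu_q^a)$ lies in $K$, so the fixed points of $\gamma$ lie in $\PP(K)$. They are thus endpoints of mirrors, and by discreteness the axis of $\gamma$ is a mirror. Hence $\mu_q^a=\mu_{q'}^b$ for some $b\ge1$. Taking norms gives $q=q'$ or $q\in E$. So the groups $\Gamma_q$ with $q\notin E$ are pairwise non-commensurable. \qed

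\section{Lattices with a transcendental trace}\label{s:rigid}
We use the stability of Fuchsian lattices, in the following form (see \cite[\S9]{Mard}). Let $\Gamma<\PSL(2,\RR)$ be a torsion-free lattice. Every homomorphism $\Gamma\to\PSL(2,\RR)$ which is close enough to the inclusion, and keeps the traces of parabolic elements equal to $\pm2$, is conjugate to the inclusion by a homeomorphism of $\PP(\RR)$.

\begin{thm}\label{thm:rigid}
Let $\Gamma_1,\Gamma_2<\PSL(2,\RR)$ be lattices such that $\Fix(\Gamma_1)\cap\Fix(\Gamma_2)$ is dense in $\PP(\RR)$. If some element of $\Gamma_1$ has transcendental trace, then $\Gamma_1\cap\Gamma_2$ has finite index in both groups.
\end{thm}

\begin{proof}
The hypotheses pass to finite index subgroups, so we may assume that both groups are torsion-free. Let $\Lambda=\langle\Gamma_1,\Gamma_2\rangle$. It suffices to show that $\Lambda$ is discrete.

Choose $\gamma_0\in\Gamma_1$ with transcendental trace $\tau_0>0$. Extend $\tau_0$ to a transcendence basis $\tau_0,\dots,\tau_r$ of the field generated by the matrix entries of $\Lambda$. Let $L$ be the field of real numbers algebraic over $\QQ(\tau_0,\dots,\tau_r)$. Each $a\in L$ is a simple root of its minimal polynomial. Replacing $\tau_0$ by a variable $\tau$ in the coefficients, we get a real analytic germ $a(\tau)$ with $a(\tau_0)=a$. The map $a\mapsto a(\tau)$ is a ring homomorphism, as one sees on each finite extension by choosing a primitive element.

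Since $\Lambda$ is finitely generated, we obtain an analytic family of homomorphisms $\rho_\tau:\Lambda\to\PSL(2,\RR)$, defined on an open interval $I$ containing $\tau_0$. Here $\rho_{\tau_0}$ is the inclusion, $\rho_\tau(\gamma_0)$ has trace $\pm\tau$, and traces equal to $\pm2$ stay constant. After shrinking $I$, the restriction of $\rho_\tau$ to $\Gamma_i$ is conjugation by a homeomorphism $\phi_{i,\tau}$.

Let $x\ne\infty$ be a common fixed point, so $x\in L$. Choose $\gamma_i\in\Gamma_i$ with $x$ as its attracting or parabolic fixed point. Then $\phi_{i,\tau}(x)$ is the corresponding fixed point of $\rho_\tau(\gamma_i)$, and so depends analytically on $\tau\in I$. The germ $x(\tau)$ is fixed by both $\rho_\tau(\gamma_1)$ and $\rho_\tau(\gamma_2)$. By continuity,
\[\phi_{1,\tau}(x)=x(\tau)=\phi_{2,\tau}(x)\]
for $\tau$ near $\tau_0$. By analyticity, $\phi_{1,\tau}(x)=\phi_{2,\tau}(x)$ for all $\tau\in I$. Such points $x$ are dense, so $\phi_{1,\tau}=\phi_{2,\tau}=:\phi_\tau$, and $\rho_\tau$ is conjugation by $\phi_\tau$ on all of $\Lambda$.

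Suppose that $\Lambda$ is not discrete. As it contains a lattice, it is then dense in $\PSL(2,\RR)$. The latter group is closed in the homeomorphism group of the circle. So conjugation by $\phi_\tau$ is a continuous injective endomorphism of $\PSL(2,\RR)$. It is therefore an automorphism, and preserves squares of traces. This gives $\tau^2=\tau_0^2$ for all $\tau\in I$, a contradiction.
\end{proof}

\begin{cor}\label{cor:fields}
A subfield $K\subset\RR$ has finite degree over $\QQ$ if and only if, for some lattice $\Gamma<\PSL(2,\RR)$, the set $\PP(K)$ is a finite union of $\Gamma$-orbits in $\Fix(\Gamma)$.
\end{cor}

\begin{proof}
One direction is Theorem \ref{thm:main}. Conversely, let $\Gamma$ be such a lattice. It preserves $\PP(K)$, so it lies in $\PGL(2,K)$. The field $K$ is generated by the entries of matrices over $K$ representing generators of $\Gamma$, together with representatives of the orbits. So $K$ is finitely generated.

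For $g\in\PSL(2,K)$, the groups $\Gamma$ and $g\Gamma g^{-1}$ have the dense set $\PP(K)$ of fixed points in common. If $\Gamma$ had a transcendental trace, its commensurator would thus be dense, by Theorem \ref{thm:rigid}. A lattice with dense commensurator is arithmetic \cite{Marg}, and so has algebraic traces, a contradiction. Hence all traces are algebraic, and $\Gamma$ is conjugate in $\PSL(2,\CC)$ to a group with algebraic entries. Cross ratios of points of $\Fix(\Gamma)$ are therefore algebraic. Applying this to $0,1,\infty,x$ shows that every $x\in K$ is algebraic. Being finitely generated, $K$ has finite degree.
\end{proof}

\end{document}
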